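\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering]{geometry}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{defi}[theor]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theor]{Remark}
\newtheorem{rems}[theor]{Remarks}
\newtheorem{Example}[theor]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
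\newcommand{\wt}{\widetilde}
\newcommand{\trdeg}{\operatorname{trdeg}}

\begin{document}

\title{Galois orbits of isogenies and the Zilber-Pink conjecture in $Y(1)^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}

\subsection{Unlikely intersections in powers of the modular curve.}
Let $Y(1)$ be the $j$-line and $\Phi_N$ the $N$-th modular polynomial. We identify points of $Y(1)$ with elliptic curves. Two isogenous points $x_1,x_2$ without complex multiplication (CM) satisfy $\Phi_N(x_1,x_2)=0$ for exactly one $N$, which we call the {\em level} of the pair.

The special subvarieties of $Y(1)^n$ are the components of the loci cut out by equations $\Phi_N(x_a,x_b)=0$ and $x_a=\alpha$, with $\alpha$ a CM point. Let $\la A\ra$ be the smallest special subvariety containing an irreducible variety $A$. For a point $s$, the dimension of $\la s\ra$ is the number of isogeny classes among its non-CM coordinates.

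Let $V\subset Y(1)^n$ be an irreducible subvariety contained in no proper special subvariety. A point $s\in V$ is {\em unlikely} if $\dim\la s\ra+\dim V<n$. The Zilber-Pink conjecture (\cite{Zi}, \cite{Pink}) predicts that the unlikely points are not Zariski dense in $V$.

\begin{Example}
On a hypersurface the unlikely points are the special points. The prediction is then the Andr\'e-Oort conjecture for $Y(1)^n$, proved by Pila \cite{Pi}.
\end{Example}

\begin{Example}\label{ex2}
A curve in $Y(1)^4$ should contain only finitely many points $s$ with $s_1$ isogenous to $s_2$ and $s_3$ isogenous to $s_4$. This is the first case for which no complete proof is available.
\end{Example}

The Pila-Zannier method needs three inputs: definability of the uniformisation, functional transcendence, and lower bounds for Galois orbits. Klingler, Ullmo and Yafaev \cite{KUY} provided the first two for the Andr\'e-Oort conjecture on all Shimura varieties. For Zilber-Pink in $Y(1)^n$ their Ax-Lindemann-Weierstra\ss\ theorem is replaced by the Ax-Schanuel theorem of Pila and Tsimerman \cite{PT}, and Habegger and Pila \cite{HP2} showed that only the third input is then missing. One has to bound the level of an isogeny by a power of the degree of its field of definition. This paper proves such a bound, except when the isogeny is close to one of its own Galois conjugates.

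\subsection{The Zilber-Pink conjecture away from Galois symmetries}
For a curve $\cC\subset Y(1)^2$, let $\cC^t$ be its transpose. Let $T_{m_1,m_2}(\cC)$ be the set of $(y_1,y_2)$ such that $\Phi_{m_1}(x_1,y_1)=\Phi_{m_2}(x_2,y_2)=0$ for some $(x_1,x_2)\in\cC$.

\begin{defi}
An irreducible curve $\cC\subset Y(1)^2$ over $\Qb$ is {\em self-related} if one of its Galois conjugates is contained in $T_{m_1,m_2}(\cC)$ with $(m_1,m_2)\neq(1,1)$, or in $T_{m_1,m_2}(\cC^t)$ for some $m_1,m_2$.

For a curve $V\subset Y(1)^n$, a pair of indices $\{a,b\}$ is {\em exceptional} if $x_a$ and $x_b$ have the same positive degree on $V$ and the projection $V_{ab}\subset Y(1)^2$ is self-related.
\end{defi}

\begin{theor}\label{main}
Let $V\subset Y(1)^n$ be an irreducible subvariety over $\Qb$, contained in no proper special subvariety.
\begin{itemize}
\item[(1)] If $V$ is a curve with at most one exceptional pair, then $V$ has only finitely many unlikely points. That is, the Zilber-Pink conjecture holds for $V$.
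\item[(2)] Let $V$ have any dimension. There is a Zariski closed subset $V'\subsetneq V$ such that every unlikely point of $V(\Qb)\setminus V'$ has a non-CM coordinate $s_a$ which is isogenous to a Galois conjugate $s_a^\sigma\neq s_a$.
\end{itemize}
\end{theor}

No assumption is made on the genus, on the boundary, on reduction modulo primes or on the degrees of the points.

\begin{rems}
\begin{itemize}
\item[(a)] Habegger and Pila \cite{HP1} proved the conjecture for curves on which at most one pair of coordinates has the same positive degree. Part (1) contains their theorem. Daw and Orr \cite{DO} treated curves whose closure contains $(\infty,\dots,\infty)$. Other curves meeting the boundary at special points or along special curves were handled by Papas and by Daw, Orr and Papas (see the introduction of \cite{Pap}). These boundary conditions fail for a general curve.
\item[(b)] Building on the work of OpenAI on $\mathcal A_2$ \cite{OA}, Papas \cite{Pap} recently settled the case of curves in $Y(1)^3$, and more generally that of two isogenies with a common coordinate. His argument uses the commutator of two endomorphisms of one reduced elliptic curve, so it does not reach Example~\ref{ex2}. We do not use his result. Combined with the proof of (1), it shows that the conjecture holds for every curve without two {\em disjoint} exceptional pairs.
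\item[(c)] We do not prove the full conjecture. For instance, curves in $Y(1)^4$ stable under $(x_1,x_2,x_3,x_4)\mapsto(x_2,x_1,x_4,x_3)$ escape part (1). The reason is given in Remark~\ref{limit}. According to the introduction of \cite{SA}, Alp\"oge has announced a proof of the conjecture for all mixed Shimura varieties, without publishing it.
\end{itemize}
\end{rems}

\subsection{Application: curves in general position}
The hypothesis of part (1) follows from a transversality condition (see Appendix~\ref{general}).

\begin{cor}\label{cor}
Let $x_1,\dots,x_n$ be non-constant functions on a smooth projective curve over $\Qb$, and let $V\subset Y(1)^n$ be the curve which they parametrise. Suppose that each $x_a$ is unramified above $\{0,1728,\infty\}$, that the sets $x_a^{-1}\{0,1728,\infty\}$ are pairwise disjoint, and that no $V_{ab}$ is Galois conjugate to its transpose. Then the Zilber-Pink conjecture holds for $V$.
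\end{cor}

When $V$ is defined over $\QQ$, the last condition only says that no plane projection of $V$ is symmetric.

\subsection{Strategy of the proof of Theorem~\ref{main}.}
Call two points $x,y\in Y(1)^2$ {\em $\Lambda$-related} if there are isogenies of degree at most $\Lambda$ from $x_1$ to $y_1$ and from $x_2$ to $y_2$, or from $x_1$ to $y_2$ and from $x_2$ to $y_1$. The arithmetic heart of the paper is the following bound.

\begin{theor}\label{galois}
There is an absolute constant $\kappa$ with the following property. Let $x=(x_1,x_2)\in Y(1)^2(\Qb)$ be a pair of isogenous non-CM points, of level $N$ and of degree $d=[\QQ(x):\QQ]$. Then either $N\leq(2d)^\kappa$, or $x$ is $(2d\log 3N)^\kappa$-related to a Galois conjugate $x^\sigma\neq x$.
\end{theor}

By the isogeny estimate it is enough to bound the height $h$ of $x_1$ by a power of $d$ times a small power of $N$. We view $x$ as a point of $X_0(N)$ and consider the sum $Z$ of its conjugates in the Mordell-Weil group of $J_0(N)$. Let $\la\cdot,\cdot\ra$ be the N\'eron-Tate pairing and $|\cdot|$ its norm. We estimate $|Z|$ in two ways which are incompatible when $h$ is large. In the next three statements $N$ is large and $C$ is a large absolute constant.

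\medskip
(i) In section~\ref{height} we show that each conjugate is long.

\begin{theor}\label{long}
One has $|x|^2\geq h/7-CN^{1/4}$.
\end{theor}

(ii) In section~\ref{collision} we show that two conjugates cannot make a markedly obtuse angle. Together with (i) this makes $Z$ long.

\begin{theor}\label{angle}
Let $M\geq C$ be an even integer with $N>M^C$ and $h>M^C+C\log N$. If $y\neq x$ is a conjugate of $x$ which is not $M^C$-related to $x$, then $\la x,y\ra\geq-Ch/M$.
\end{theor}

\begin{rem}
The proof uses an auxiliary function vanishing along horizontal transport. This idea comes from the $G$-function method of Bombieri \cite{Bo} and Andr\'e \cite{An1}. In \cite{OA} and \cite{Pap} it is applied to a point and one of its conjugates, near a fixed centre. Here there is no centre and no fixed curve, and the function does not depend on $N$.
\end{rem}

(iii) In section~\ref{trace} we show that $Z$ is short.

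\begin{theor}\label{short}
Suppose that $\log N\leq M$, $M^C<N$ and $h\geq\log N$, and that no two distinct conjugates of $x$ are $M^C$-related. Then
$$|Z|^2\leq \frac{Cd^2}{M}\left(h\log^3N+|x|^2\right).$$
\end{theor}

\begin{rem}\label{limit}
The global input is the theorem of Kolyvagin and Logachev. The use of rank zero quotients of $J_0(N)$ goes back to Mazur \cite{Ma}, and the winding quotient to Merel \cite{Me}. The closest earlier work is that of Parent \cite{Par}. Assuming a conjecture of Brumer, he combined the winding quotient with Arakelov theory to bound by $O(p^5\log p)$ the height of the quadratic points of $X_0(p)$ not coming from $X_0^+(p)(\QQ)$.

We use instead the approximate functional equation, read as an identity between correspondences on the Mordell-Weil group. Its long half consists of effective correspondences, so it contributes with a favourable sign. If $Z$ is invariant under the Fricke involution, it projects to a torsion point of every newform quotient with even functional equation, and the method gives nothing.
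\end{rem}

(iv) In section~\ref{final} we deduce Theorem~\ref{galois}, and then Theorem~\ref{main} by the counting argument of \cite{HP2}.

\section{Notations}
\begin{itemize}
\item Implied constants and the letter $C$ denote absolute constants, unless stated otherwise. The value of $C$ may change from line to line. In sections~\ref{green} to~\ref{trace}, $N$ exceeds an absolute constant.
\item $X=X_0(N)$, $J$ is its Jacobian and $w$ the Fricke involution. The map $\pi:X\to\PP^1$ is $j(\tau)$, of degree $\psi\geq N$. A non-CM point of $X$ is determined by the pair $(j(\tau),j(N\tau))$.
\item $h$ is the absolute logarithmic height on $\PP^1$, and $h(x)=h(\pi x)$ for $x\in X(\Qb)$. If two elliptic curves are linked by an isogeny of degree $m$, then by \cite[Theorem 1.1]{Paz}
\begin{equation}\label{paz}
|h(x_1)-h(x_2)|\leq 12\log m+10.
\end{equation}
\item By the Masser-W\"ustholz isogeny estimate, in the form \cite[Th\'eor\`eme 1.4]{GR}, a non-CM pair of level $N$ and degree $d$ satisfies
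\begin{equation}\label{isog}
N\ll d^2\,(h(x_1)+\log 2d)^2.
\end{equation}
\item $v$ runs over the places of $\QQ$. In a sum $\sum_v$, each term is averaged over the embeddings into $\CC_v$ of a number field containing the data.
\item $c_\infty=\log 6N$ and $c_p=-\log|6N|_p$. Thus $c_p=0$ for $p\nmid6N$, and $\sum_vc_v\ll\log N$.
\item $\xi\in\mathrm{Pic}(X)\otimes\QQ$ is the class of $\pi^*(b)/\psi$, for any $b\in\PP^1$. By the Manin-Drinfeld theorem it is also the class of every cusp. A divisor $D$ defines the element $D-(\deg D)\xi$ of $J(\Qb)\otimes\RR$, and $\la D,D'\ra$ is the N\'eron-Tate pairing of these elements.
\item We use the following consequence of the arithmetic B\'ezout theorem \cite[\S2.2]{KPS}. Let an algebraic subset of $\mathbb A^m$ be defined by polynomials of degree at most $D$ and logarithmic height at most $\eta$. Then its components have degree at most $D^m$. If a coordinate is constant on a component, its value has height at most $c(m)D^{c(m)}(\eta+1)$.
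\end{itemize}

\section{Green functions on $X_0(N)$}\label{green}

\subsection{The local pairings}
We work on the Riemann surface $X(\CC)$ if $v=\infty$, and on the Berkovich curve over $\CC_p$ if $v=p$. References for potential theory on the latter are \cite{Zh} and \cite{Th}.

Let $\mu_{1,v}$ be the Haar probability measure on $|j|=1$ if $v=\infty$, and the Dirac mass at the Gauss point otherwise. Put $\mu_v=\pi^*\mu_{1,v}/\psi$, and let $B_v$ be its support. Let $g_v(x,y)$ be the symmetric function with
$$dd^cg_v(\cdot,y)=\mu_v-\delta_y,\qquad\int g_v(\cdot,y)\,d\mu_v=0.$$
In level one it is $g_{1,v}(a,b)=-\log|a-b|+\log^+|a|+\log^+|b|$. By uniqueness,
\begin{equation}\label{push}
g_v(x,\pi^*b)=g_{1,v}(\pi x,b).
\end{equation}
The same formula holds for the natural map $X_0(N)\to X_0(N_0)$ when $N_0\mid N$.

For $x\neq y$ in $X(\Qb)$ put $G(x,y)=\sum_vg_v(x,y)$. By N\'eron's decomposition, with the corresponding normalisation of the pairing, $\la D,D'\ra=-G(D,D')$ for disjoint divisors of degree zero. Apply this to $x-\pi^*b/\psi$ and $y-\pi^*b'/\psi$. Since $\sum_vg_{1,v}(a,b)=h(a)+h(b)$, formula \eqref{push} gives
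\begin{equation}\label{neron}
\la x,y\ra=\frac{h(x)+h(y)}{\psi}-G(x,y).
\end{equation}

\subsection{A uniform lower bound}

\begin{lem}\label{lower}
For all $v,x,y$ one has $g_v(x,y)\geq-Cc_v/\psi$. In particular, for $x\neq y$,
\begin{equation}\label{obtuse}
\la x,y\ra\leq\frac{h(x)+h(y)+C\log N}{\psi}.
\end{equation}
\end{lem}

\begin{proof}
In each variable $g_v$ is superharmonic off $B_v$, so it suffices to take $x,y\in B_v$. If $v=p\nmid N$, then $X$ has good reduction, $B_v$ is a single point, and $g_v$ vanishes there.

Let $v=\infty$. Let $K_t\geq0$ be the heat kernel of $\Gamma_0(N)\backslash\HH$, whose volume is $\mathrm{vol}\asymp\psi$, and put
$$\mathbf g(x,y)=2\pi\int_0^\infty\bigl(K_t(x,y)-1/\mathrm{vol}\bigr)\,dt.$$
For $x\in B_\infty$, the number $K_1(x,x)$ is at most its analogue in level one, hence is $O(1)$. Selberg's bound $\lambda_1\geq3/16$ \cite{Se} gives $|K_t(x,y)-1/\mathrm{vol}|\ll e^{-3t/16}$ for $t\geq1$ and $x,y\in B_\infty$. Use this for $t\geq6\log\psi$, and positivity for smaller $t$. We obtain $\mathbf g\geq-C\log N/\psi$ on $B_\infty^2$.

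Put $U(x)=\int\mathbf g(x,\cdot)\,d\mu_\infty$. The function $\mathbf g(\cdot,y)-U$ has the same Laplacian as $g_\infty(\cdot,y)$. It is harmonic and square integrable near the cusps, so it extends across them. Hence
$$g_\infty(x,y)=\mathbf g(x,y)-U(x)-U(y)+\int U\,d\mu_\infty.$$
By unfolding, $\psi U$ is the pull-back of the function $U$ of level one. So $U=O(1/\psi)$ on $B_\infty$, which settles this case.

Let $v=p$ and $N=p^kN_0$, with $k\geq1$ and $p\nmid N_0$. Consider the universal deformation of a supersingular curve over $\overline{\mathbb F}_p$, with a parameter $u$ lifting the Hasse invariant \cite[Ch.~12]{KM}. In the formal group, write $[p](T)=\sum a_iT^i$. Then $a_1=p$, $a_i\in(p)$ for $i<p$, $a_p$ is a unit times $u$ modulo $p$, $a_i\in(p,u)$ for $i<p^2$, and $a_{p^2}$ is a unit.

Let $\mathcal H$ be the completed residue field at the Gauss point of the disc $|u|\leq|p|^{p/(p+1)}$ over $\CC_p$. Its residue field is $\overline{\mathbb F}_p(t)$. Let $T_i$ be a point of order $p^i$ with $[p]T_{i+1}=T_i$. The Newton polygons show that $T_i$ has valuation $p^{2-2i}/(p^2-1)$. After rescaling, the residues $z_i$ of the $T_i$ satisfy
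$$\epsilon z_1^{p^2-1}+tz_1^{p-1}+1=0,\qquad\epsilon z_{i+1}^{p^2}=z_i,\qquad\epsilon\in\overline{\mathbb F}_p^\times.$$
So $\mathcal H(T_k)$ has degree at least $(p^2-1)p^{2k-2}$ over $\mathcal H$. This is the number of points of order $p^k$, so Galois permutes these points transitively. The $N_0$-torsion is rational over $\mathcal H$.

Let $\eta$ be the image of this Gauss point in the $j$-line. We have shown that each point of $X_0(N_0)$ above $\eta$ has a single preimage in $X$. The Green function of $X_0(N_0)$ is non-negative, so \eqref{push} gives $g_p(\cdot,y)\geq0$ on $\pi^{-1}(\eta)$.

Modulo $p$, the series $j(u)-j(0)$ has order at most $12$. Hence $\eta$ corresponds to a disc $|j-j(0)|\leq r$ with $|p|^{12}\leq r<1$. There is therefore a function $\varphi$ on the $j$-line with $dd^c\varphi=\delta_\eta-\mu_{1,p}$, $\varphi(\eta)=0$ and $0\leq\varphi\leq12\log p$. The function $g_p(\cdot,y)+\pi^*\varphi/\psi$ is superharmonic off $\pi^{-1}(\eta)$ and non-negative on it. Thus $g_p\geq-12\log p/\psi$.
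\end{proof}

\subsection{Modular forms}
For a modular form $f$ of weight $k$ on $\Gamma_0(N)$, put
$$\|f\|_v=|f^{12}/\Delta^k|_v^{1/12}\,\max(1,|j|_v)^{-k/12}.$$
If $f$ is defined over $\QQ$ and $f(x)\neq0$, the product formula gives $\sum_v\log\|f\|_v(x)=-kh(x)/12$.

\begin{lem}\label{jensen}
\begin{itemize}
\item[(1)] If $f(x)\neq0$ and $f$ vanishes to order at least $T$ at a non-elliptic, non-cuspidal point $y$, then
$$Tg_v(x,y)\leq\log\sup\|f\|_v-\log\|f\|_v(x)+Ckc_v.$$
\item[(2)] The forms $E_4(\tau)$, $E_6(\tau)$, $E_4(N\tau)$, $E_6(N\tau)$ and $E_2(\tau)-NE_2(N\tau)$ satisfy $\log\sup\|f\|_v\leq Cc_v$.
\end{itemize}
\end{lem}

\begin{proof}
The divisor $D=\operatorname{div}(f^{12}/\Delta^k)+k\pi^*\infty$ is effective of degree $k\psi$. Comparing Laplacians,
$$12\log\|f\|_v=12\int\log\|f\|_v\,d\mu_v-g_v(\cdot,D).$$
Applying Lemma~\ref{lower} to $D-12Ty$ gives (1).

For (2), the $\SL_2(\ZZ)$-translates of these forms are expressed through $E_k(\tau)$ and $e^{-k}E_k((a\tau+b)/e)$, with $ae=N$. Their expansions lie in $N^{-6}\ZZ[\zeta_N][[q^{1/N}]]$, which gives the bound at finite places by the $q$-expansion principle. At infinity the supremum is attained above $|j|=1$. There we may take $\tau$ in a fixed compact set, and the translates are $O(N^C)$.
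\end{proof}

\section{The N\'eron-Tate height of a point: proof of Theorem~\ref{long}.}\label{height}

Let $\cZ$ be the reduced divisor $\pi^{-1}\{0,1728,\infty\}$.

\begin{lem}\label{discs}
For every $v$ there are disjoint open discs $D_b$ around $b=0,1728,\infty$, not meeting the support of $\mu_{1,v}$, with coordinates $s_b:D_b\to\{|s|<1\}$ vanishing at $b$, such that:
\begin{itemize}
\item[(1)] $g_{1,v}(\cdot,b)\leq-\log|s_b|+Cc_v$ on $D_b$, and $g_{1,v}(\cdot,b)\leq Cc_v$ outside $D_b$;
\item[(2)] each component of $\pi^{-1}(D_b)$ is a unit disc, on which $\pi$ is given by $s_b=t^e$.
\end{itemize}
\end{lem}

\begin{proof}
For $v=\infty$ take small fixed discs. For $v=p$ and $b=\infty$ take $|j|>1$ with the Tate parameter.

For $v=p$ and $b=0$, resp.\ $1728$, use the family $y^2=x^3+tx+1$, resp.\ $y^2=x^3+x+t$. It has a model with good reduction on a disc $|t|<|6|_p^C$. After shrinking this disc by a factor $|6|_p^C$, the function $j-b$ is a constant times the cube, resp.\ the square, of a coordinate.

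Rescale $t$ so that this disc is the unit disc. Lift an $N$-torsion point of the central fibre to a section $P$. Then $[N]P$ lies in the formal group, with parameter divisible by $t$. Division by $N$ in the formal group is analytic in radius $|N|_p^2$. So the $N$-torsion is constant on $|t|<|N|_p^2$.

Let $D_b$ be the image of this smaller disc. The components of $\pi^{-1}(D_b)$ are quotients of it by groups of rotations, and the radius of $D_b$ is at least $|6N|_p^C$.
\end{proof}

\begin{lem}\label{local}
If $x\notin\cZ$, then
$$g_v(x,\pi^*\pi x-x)+g_v(x,\cZ)\geq\sum_bg_{1,v}(\pi x,b)-Cc_v.$$
If $z\in\cZ$ is unramified above $b\in\{0,1728\}$, then $g_v(z,\pi^*b-z)\leq Cc_v$.
\end{lem}

\begin{proof}
The left side of the first inequality has at most $4\psi$ terms, and Lemma~\ref{lower} applies to each. This suffices if $\pi x$ lies in no $D_b$.

Otherwise $x$ has coordinate $t$ in one of the discs of Lemma~\ref{discs}(2). On this disc $g_v(x,\cdot)+Cc_v/\psi$ is non-negative, so it dominates the Green function of the disc. Sum the latter over the centre and the points $\zeta t$, with $\zeta^e=1$ and $\zeta\neq1$. At a finite place the sum is at least $-e\log|t|$. At infinity it is
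$$-\log|t|+\sum_{\zeta\neq1}\log\left|\frac{1-\zeta|t|^2}{t(1-\zeta)}\right|\geq-e\log|t|-\log e.$$
As $e\leq N$ and $t^e=s_b(\pi x)$, the first inequality follows from Lemma~\ref{discs}(1).

For the second, \eqref{push} shows that $g_v(z,\pi^*b-z)$ is the limit of $g_{1,v}(\pi x,b)-g_v(x,z)$ as $x\to z$. The same comparison gives $g_v(x,z)\geq-\log|s_b(\pi x)|-Cc_v/\psi$.
\end{proof}

Let $z$ be an elliptic point of $X$, that is, a point as in the second part of the lemma. Since $\la z,\pi^*b\ra=0$, formula \eqref{neron} gives
$$|z|^2\leq G(z,\pi^*b-z)\ll\log N.$$
There are $O(N^{1/10})$ elliptic points. All other points above $0$ and $1728$ have ramification index $3$ and $2$ respectively. Hence in $J(\Qb)\otimes\RR$ the class of $\cZ$ is a combination of the elliptic points, with coefficients $2/3$ and $1/2$. It follows that $|\cZ|^2\ll N^{1/4}$. Moreover $\deg\cZ=(5/6+o(1))\psi$.

Now let $x$ be as in Theorem~\ref{long}. All points of $\pi^*\pi x$ have height $h$, and $\la x,\pi^*\pi x\ra=0$. By \eqref{neron} and Lemma~\ref{local},
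\begin{align*}
|x|^2&\geq G(x,\pi^*\pi x-x)-2h\\
&\geq3h-G(x,\cZ)-2h-C\log N\\
&\geq\Bigl(1-\frac{\deg\cZ}{\psi}\Bigr)h-|x|\,|\cZ|-C\log N.
\end{align*}
Since $|x|\,|\cZ|\leq|x|^2/100+25|\cZ|^2$, the theorem follows. \qed

\section{The angle between two conjugates: proof of Theorem~\ref{angle}.}\label{collision}

\subsection{A differential ring}
For a function $f(\tau)$ to which a weight $k$ is attached, put $\delta f=\frac6{\pi i}f'-kE_2f$, of weight $k+2$. This is twelve times the Serre derivative. Ramanujan's equations give $\delta E_4=-4E_6$ and $\delta E_6=-6E_4^2$. They also give $\delta^2f=-E_4f$ when $f$ is a polynomial of degree at most one, taken with weight $-1$.

Let $\cL$ be the space of polynomials $\ell(\tau_1,\tau_2)$ of degree at most one in each variable, with weight $(-1,-1)$. It is the tensor product of the standard representations of two copies of $\SL_2$. At every point of $\HH^2$ the four quantities
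$$u_\emptyset=\ell,\quad u_1=\delta_1\ell,\quad u_2=\delta_2\ell,\quad u_{12}=\delta_1\delta_2\ell$$
are linear coordinates on $\cL$. The quantity $\det u=u_\emptyset u_{12}-u_1u_2$ is a non-zero constant times the determinant of $\ell$. We call $\ell$ {\em non-degenerate} if it does not vanish. Each copy of $\SL_2(\CC)$ acts transitively on the non-degenerate $\ell$ up to scalars.

Let $\cP=\ZZ[Q_1,R_1,Q_2,R_2,u_\emptyset,u_1,u_2,u_{12}]$, where $Q_a,R_a$ stand for $E_4(\tau_a),E_6(\tau_a)$. This ring is graded by the degree in $u$ and by the two weights. The formulas above define commuting derivations $\delta_1,\delta_2$ on it. We write the second factor of $\cP\otimes\cP$ with indices $3,4$ and variables $u'$.

Fix $k$, and let $\cW$ be the space of polynomials of bidegree $(k,k)$ on $\cL\times\cL$. An element $P\in\cP\otimes\cP$ of bidegree $(k,k)$ in $(u,u')$, homogeneous for the four weights, defines a holomorphic map $\wt P:\HH^4\to\cW$. This map is a vector valued modular form for $\SL_2(\ZZ)^4$, and $\wt{\delta_aP}=\delta_a\wt P$.

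Take $\ell_N=\frac{\pi i}6(\tau_2-N\tau_1)$. At the point $(\tau,N\tau)$ its coordinates are
$$u_\emptyset=0,\quad u_1=-N,\quad u_2=1,\quad u_{12}=E_2(\tau)-NE_2(N\tau).$$
So
$$P_N(\tau,\tau')=\wt P(\tau,N\tau,\tau',N\tau')(\ell_N,\ell_N)$$
is a modular form on $\Gamma_0(N)$ in each variable. It is a polynomial in $N$ and in the forms of Lemma~\ref{jensen}(2).

\subsection{The auxiliary function}
Put $k=M^2$, $D=k^7$ and $T=MD$.

\begin{lem}\label{siegel}
There is a non-zero $F\in\cP\otimes\cP$ of bidegree $(k,k)$ and weights $(D,D,D,D)$, with coefficients at most $T^{CT}$, such that for every $\ell\in\cL$ the function $\wt F(\cdot)(\ell,\ell)$ vanishes to order $T$ along $\{\tau_3=\tau_1,\ \tau_4=\tau_2\}$.
\end{lem}

\begin{proof}
There are $\gg k^6D^4$ monomials of the required degrees and weights. It suffices that the product map $\cP\otimes\cP\to\cP$ kill $\delta_3^a\delta_4^bF$ for all $a+b<T$. Each image has degree $2k$ in $u$ and weights $O(T)$, so it has $O(k^3T^2)$ coefficients. This makes $O(k^3T^4)=O(k^5D^4)$ linear equations, with integer coefficients at most $T^{CT}$. For large $M$, Siegel's lemma applies.
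\end{proof}

For $\alpha\in\mathbb N^4$ with $|\alpha|\leq D$, put $F^\alpha=\delta^\alpha F$. Its degree and weights are $O(D)$, and its coefficients are at most $T^{CT}$. The form $F_N^\alpha$ vanishes to order at least $T-D$ along $\tau=\tau'$.

\subsection{The zero estimate}

\begin{lem}\label{zero}
Under the hypotheses of Theorem~\ref{angle}, there is $\alpha$ with $|\alpha|\leq D$ and $F_N^\alpha(x,y)\neq0$.
\end{lem}

\begin{proof}
Suppose not. In the affine space with coordinates $Q_a,R_a,j_a,u,u'$, let $\Sigma$ be defined by the equations
$$F^\alpha=0\quad(|\alpha|\leq D),\qquad j_a(Q_a^3-R_a^2)=1728Q_a^3\quad(1\leq a\leq4),$$
and by the non-vanishing of $\det u$, $\det u'$ and all $Q_aR_a(Q_a^3-R_a^2)$. The pair $(x,y)$ gives a complex point of $\Sigma$. Take a component through this point, and let $W\subset Y(1)^4$ be the closure of its image under $(j_a)$. Then $W$ contains $(x_1,x_2,y_1,y_2)$.

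The B\'ezout bounds have two consequences. First, a coordinate which is constant on $W$ has height at most $M^C$. By \eqref{paz} and the lower bound on $h$, no coordinate is constant. Second, if $\Phi_m(j_a,j_b)=0$ on $W$, then $m\leq\deg\Phi_m\leq M^C$.

Partition $\{1,2,3,4\}$ into blocks according to the modular relations which hold on $W$. Since $N>M^C$, the indices $1,2$ lie in different blocks, and so do $3,4$. Since $x$ and $y$ are not $M^C$-related, one of $3,4$ lies in a block containing neither $1$ nor $2$.

By the Andr\'e-Deligne normality theorem (\cite[Theorem 1]{An2}, \cite[\S3]{Mo}), the connected algebraic monodromy group $H\subset\SL_2^4$ of a smooth dense open subset of $W$ is a product of diagonally embedded copies of $\SL_2$, one for each block. Therefore $H(\CC)$ is transitive on the pairs $(\ell,\ell')$ of non-degenerate elements, up to scalars. Indeed, one moves $\ell$ with the block of $1$, and then $\ell'$ with a block containing neither $1$ nor $2$.

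For $i\leq D$ and $\tau\in\HH^4$, let $S_i(\tau)\subset\cW$ be the span of the $\wt{F^\alpha}(\tau)$ with $|\alpha|\leq i$. It is also the span of the ordinary partial derivatives of $\wt F$ of order at most $i$, and it is equivariant under $\SL_2(\ZZ)^4$. Choose a smooth dense open subset of $W$, contained in the image of $\Sigma$, over which each $S_i$ has constant dimension. Let $\wt W$ be a connected component of its preimage in $\HH^4$.

We now argue as in Shidlovskii's lemma. As $\dim\cW\leq k^6$, there is $i$ with $D-k^6-1\leq i<D$ such that $S_i=S_{i+1}$ on $\wt W$. The derivatives of sections of $S_i$ lie in $S_{i+1}$. So $S_i$ is a constant subspace along $\wt W$, and it is stable under $H$.

By homogeneity and the definition of $\Sigma$, the elements of $S_i$ have a common zero $(\ell,\ell')$ with both entries non-degenerate. By transitivity they vanish at all such pairs. Hence $S_i=0$.

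Thus $\wt F$ vanishes to order at least $D-k^6$ at a point of $\wt W$. So does the coefficient in $F$ of each monomial in $u,u'$, because these monomials form a holomorphic frame of $\cW$. Such a coefficient is a modular form in four variables, of weights at most $D+k$. Near our point it is a unit times a polynomial in $j_1,\dots,j_4$ of total degree at most $(D+k)/3<D-k^6$. All the coefficients therefore vanish, which contradicts $F\neq0$.
\end{proof}

\subsection{Proof of Theorem~\ref{angle}}
Take $\alpha$ as in Lemma~\ref{zero}, and extend $\|\cdot\|_v$ to forms in two variables. Apply Lemma~\ref{jensen}(1) to $F_N^\alpha(\cdot,y)$:
$$(T-D)\,g_v(x,y)\leq\log\sup\|F_N^\alpha\|_v-\log\|F_N^\alpha\|_v(x,y)+CDc_v.$$
By Lemma~\ref{jensen}(2), the first term on the right is at most $CDc_v$, plus $CT\log T$ if $v=\infty$. Summing over $v$ and using the product formula,
$$(T-D)\,G(x,y)\leq C(Dh+D\log N+T\log T).$$
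So $G(x,y)\leq Ch/M$, and the theorem follows from \eqref{neron}. \qed

\section{The trace is short: proof of Theorem~\ref{short}.}\label{trace}

\subsection{Hecke correspondences}
Let $R\subset M_2(\ZZ)$ be the order of matrices whose lower left entry is divisible by $N$. Let $H_n$ be the correspondence $\tau\mapsto\sum\gamma\tau$, where $\gamma$ runs over the classes modulo $\Gamma_0(N)$ of {\em all} elements of $R$ of determinant $n$.

In modular terms, $H_nx$ is the sum of the targets of the degree $n$ isogenies of the diagram $x=(E\to E')$. So $H_n$ is defined over $\QQ$, and each point of $H_nx$ is $n$-related to $x$. As $R$ is stable under the adjugate, $H_n$ is self-adjoint for the N\'eron-Tate pairing.

Let $\cG=\mathrm{PGL}_2(\QQ)^+$, and let $\Gamma\subset\cG$ be the image of $\Gamma_0(N)$. For $\gamma\in\cG$, let $n(\gamma)$ be the determinant of a primitive element of $R$ representing $\gamma$. Then $n(\gamma^{-1})=n(\gamma)$ and $n(\gamma\gamma')\leq n(\gamma)n(\gamma')$, and $n(\gamma)=1$ only for $\gamma\in\Gamma$.

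A bi-invariant function $f$ on $\cG$ defines a correspondence $[f]:\tau\mapsto\sum_{\gamma\in\Gamma\backslash\cG}f(\gamma)\,\gamma\tau$. Put $\Theta(s)=\sum_{\gamma\in\Gamma\backslash\cG}n(\gamma)^{-s}$.

\begin{lem}\label{degrees}
If $1/(200\log N)\leq\delta\leq1/\log\log N$, then
$$\Theta(2+\delta)\ll\log^2N\qquad\text{and}\qquad\Theta(2+\delta)\ll\Theta(2+2\delta).$$
If $1\leq Y\leq N$, then $\sum_n\frac{\deg H_n}n\log(2n)\,e^{-n/Y}\ll Y\log^3N$.
\end{lem}

\begin{proof}
We have $\zeta(2s)\Theta(s)=\sum\deg H_n\,n^{-s}=\prod_p\zeta_p(s)$. For $p\nmid N$, the factor $\zeta_p(s)$ is that of $\zeta(s)\zeta(s-1)$. For $p\mid N$,
$$\zeta_p(s)=(1-1/p)^{-2}\int_{R\otimes\ZZ_p}|\det\gamma|_p^{s-2}\,d\gamma,$$
for the additive probability measure. The first bound follows from $\prod_{p\mid N}(1-1/p)^{-2}\ll\log N$.

The mean valuation of $\det\gamma$ is at most $2/(p-1)$, as one sees by integrating first over one diagonal entry. By Jensen's inequality, for $p\mid N$,
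$$\zeta_p(2+2\delta)\geq\zeta_p(2)\exp\Bigl(-\frac{4\delta\log p}{p-1}\Bigr).$$
Since $\sum_{p\mid N}\log p/(p-1)\ll\log\log N$, the second bound follows.

For the last bound take $\delta=1/\log N$, and use $\log(2n)e^{-n/Y}\ll(Y/n)^{1+\delta}\log N$.
\end{proof}

\subsection{The functional equation on the Mordell-Weil group}
For $Y>0$ put
$$A_Y=\sum_{n\geq1}\frac{e^{-2\pi n/Y}}n\,H_n.$$

\begin{lem}\label{winding}
On $J(\QQ)\otimes\RR$ one has $A_M=wA_{N/M}$.
\end{lem}

\begin{proof}
Let $f$ be a newform of weight two and level dividing $N$. Let $S_f\subset S_2(\Gamma_0(N))$ be the space which it spans with its oldforms. On $S_f$, the series $\mathcal D(s)=\sum H_nn^{-s}$ is the product of the local Godement-Jacquet zeta integrals of the characteristic functions of the orders $R_p=R\otimes\ZZ_p$.

By \cite[Theorem 3.3]{GJ}, each local integral is $L_p(f,s)$ times a Laurent polynomial in $p^{-s}$. Moreover it satisfies the local functional equation, with the $\varepsilon$-factor of $f$. In particular $\mathcal D(s)/L(f,s)$ is entire.

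The dual of $R$ for the trace form is $w^{-1}R$, where $w=\left(\begin{smallmatrix}0&-1\\N&0\end{smallmatrix}\right)$. So the Fourier transform of $1_{R_p}$ is $|N|_p1_{w^{-1}R_p}$. Its zeta integral at $2-s$ is $|N|_p^{s-1}w$ times that of $1_{R_p}$ at $2-s$. The archimedean root number in weight two is $-1$. Combining this with the functional equation of $L(f,s)$, we find that $\mathcal D^*(s)=(2\pi)^{-s}\Gamma(s)\mathcal D(s)$ satisfies
$$\mathcal D^*(s)=-N^{1-s}\,w\,\mathcal D^*(2-s).$$
Shifting the contour in
$$A_M=\frac1{2\pi i}\int_{(2)}\mathcal D(1+z)\,\Gamma(z)\,(M/2\pi)^z\,dz$$
gives $A_M-wA_{N/M}=\mathcal D(1)$ on $S_f$. This operator vanishes if $L(f,1)=0$.

The vanishing of $L(f,1)$ depends only on the Galois orbit of $f$ \cite{Sh}. If it holds, $A_M-wA_{N/M}$ is zero on the isogeny factor of $J$ attached to this orbit, because $\QQ$-endomorphisms act faithfully on differentials. If it fails, that factor has finitely many rational points, by the theorem of Kolyvagin and Logachev \cite{KL}.
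\end{proof}

\subsection{An amplifier}
The next lemma dominates the non-trivial terms of $A_M$ by those of a positive operator.

\begin{lem}\label{ampl}
There is a bi-invariant function $\beta\geq0$ on $\cG$, supported on $n(\gamma)\leq M^C$, with $\deg[\beta]\leq M^C$ and $\la P,[\beta]P\ra\geq0$ for all $P$, such that
$$\beta(1)=1,\qquad\beta(\gamma)\geq\frac3{2n(\gamma)}\quad\text{for }2\leq n(\gamma)\leq M^2.$$
\end{lem}

\begin{proof}
Put $\delta=1/(200\log M)$. By Lemma~\ref{degrees},
$$\sum_{n(e)>Y}n(e)^{-2-2\delta}\leq Y^{-\delta}\Theta(2+\delta)\leq\frac{\Theta(2+2\delta)}{100}$$
for $Y=M^C$ with a suitable $C$. Here and below $e$ runs over $\Gamma\backslash\cG$.

Let $b(e)=n(e)^{-1-\delta}$ if $n(e)\leq YM^2$, and $b(e)=0$ otherwise. Put $S=\sum b(e)^2\geq1$ and
$$\beta(\gamma)=S^{-1}\sum_eb(e)\,b(e\gamma^{-1}).$$
Then $[\beta]=[b]^2/S$ with $[b]$ self-adjoint, which gives the positivity. The bounds on the support and the degree are clear from Lemma~\ref{degrees}.

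Let $2\leq n=n(\gamma)\leq M^2$ and $m=n^{1+\delta}$. When $b(e)$ and $b(e\gamma^{-1})$ are both non-zero, their ratio lies in $[1/m,m]$. Hence
$$b(e)\,b(e\gamma^{-1})\geq\frac{b(e)^2+b(e\gamma^{-1})^2}{m+1/m}.$$
Both are non-zero as soon as $n(e)\leq Y$ or $n(e\gamma^{-1})\leq Y$. Summing over $e$ gives $\beta(\gamma)\geq1.98/(m+1/m)$. Finally $m+1/m\leq\frac54e^{0.01}n<1.27n$.
\end{proof}

\subsection{Proof of Theorem~\ref{short}}
Write $A_M=[a]$, so that
$$a(\gamma)=\sum_{m\geq1}\frac{e^{-2\pi m^2n(\gamma)/M}}{m^2n(\gamma)}\leq\frac{a(1)}{n(\gamma)},\qquad0.9\leq a(1)\leq2.$$
Let $A'$ be the part of $A_M$ with $n(\gamma)>M^2$. By Lemma~\ref{degrees}, $\deg A'\ll e^{-M}M\log^3N$, so $\deg A'\leq1/10$. The eigenvalues of $A'$ are bounded by its degree. Therefore $|\la Z,A'Z\ra|\leq|Z|^2/10$.

By Lemma~\ref{ampl},
$$\tfrac23a(1)[\beta]=A_M-A'-\tfrac13a(1)\,\mathrm{Id}+[\nu],$$
where $\nu\geq0$ vanishes on $\Gamma$, is supported on $n(\gamma)\leq M^C$, and satisfies $\deg[\nu]\leq M^C$. The left side is a positive operator. Since $Z$ is defined over $\QQ$, Lemma~\ref{winding} gives
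\begin{equation}\label{key}
\tfrac15|Z|^2\leq\la Z,[\nu]Z\ra+\la Z,wA_{N/M}Z\ra.
\end{equation}

The right side is a combination, with non-negative coefficients, of terms $\la x',y\ra$. Here $x'$ is a conjugate of $x$, and $y=\gamma x''$ or $y=w\gamma x''$ for a conjugate $x''$.

To the terms with $y\neq x'$ we apply \eqref{obtuse} and \eqref{paz}. By Lemma~\ref{degrees} their total is at most
$$C\,\frac{d^2h}{\psi}\Bigl(M^C+\frac NM\log^3N\Bigr)\ll\frac{d^2h\log^3N}M.$$

It remains to bound the terms with $y=x'$. A lift to $\HH$ of a non-CM point has trivial stabiliser in $\cG$. So for given $x',x''$, at most one class $\gamma\in\Gamma\backslash\cG$ occurs in each of the two sums.

No such term comes from $[\nu]$. For $x'=x''$ it would force $\gamma\in\Gamma$, and for $x'\neq x''$ the two points would be $M^C$-related.

A term $x'=w\gamma x''$ has $n(\gamma)>M$. This follows from the hypothesis if $x'\neq x''$. If $x'=x''$, it gives an isogeny of degree $n(\gamma)$ between the two coordinates of $x'$, so $n(\gamma)\geq N$. Its coefficient is thus at most $2/M$. These terms contribute at most $2d^2|x|^2/M$ to \eqref{key}, and the theorem is proved. \qed

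\section{End of the proof of Theorem~\ref{main}.}\label{final}

\subsection{Proof of Theorem~\ref{galois}}
We may assume that $N$ is large. Let $M$ be the least even integer exceeding $C_1d\log^3N$, where $C_1$ is a large constant. Let $C$ be admissible in Theorems~\ref{long}, \ref{angle} and~\ref{short}.

If two distinct conjugates of $x$ are $M^C$-related, the second alternative of the theorem holds. If $N\leq M^C$, the first one holds. Assume that we are in neither case. We claim that
\begin{equation}\label{hbound}
h\ll N^{1/4}+M^C.
\end{equation}
To prove this we may suppose that $h>M^C+C\log N$. Theorems~\ref{angle} and~\ref{short} then give
$$d|x|^2-\frac{Cd^2h}M\leq|Z|^2\leq\frac{Cd^2}M\left(h\log^3N+|x|^2\right).$$
For $C_1$ large enough this implies $|x|^2\leq h/14$. Theorem~\ref{long} now gives \eqref{hbound}.

Inserting \eqref{hbound} into \eqref{isog}, we get $N\ll d^2N^{1/2}+d^2M^{2C}$. As $M\ll d\log^3N$, this bounds $N$ by an absolute power of $2d$. \qed

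\subsection{Counting}
Call a point $s\in Y(1)^n(\Qb)$ {\em $\kappa$-tame} if each pair $(s_a,s_b)$ of isogenous non-CM coordinates has level at most $(2[\QQ(s_a,s_b):\QQ])^\kappa$. This property is stable under Galois conjugation and under coordinate projections. In the rest of this section, implied constants may depend on $V$ and $\kappa$.

\begin{prop}\label{count}
Let $V$ be as in Theorem~\ref{main}. For every $\kappa$, the $\kappa$-tame unlikely points are not Zariski dense in $V$.
\end{prop}

This is the argument of Habegger and Pila \cite{HP2}, restricted to tame points. We give it for completeness. The defect of an irreducible $A\subset V$ is $\operatorname{def}A=\dim\la A\ra-\dim A$. One calls $A$ {\em optimal} if every strictly larger irreducible subvariety of $V$ has strictly larger defect. We use four results.
\begin{itemize}
\item[(A)] The function $j$ is definable in $\RR_{\mathrm{an,exp}}$ on the standard fundamental domain $\mathcal F$ (\cite{PeS}, and \cite{KUY} for all arithmetic varieties).
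\item[(B)] Let $\mathcal X\subset\RR^a\times\RR^b$ be definable and let $\varepsilon>0$. There is $c$ with the following property. Suppose that more than $cB^\varepsilon$ distinct $z$ occur in points $(y,z)\in\mathcal X$ with $y$ of degree at most $2$ and multiplicative height at most $B$. Then $\mathcal X$ contains a path $(y(t),z(t))$, continuous on $[0,1]$ and analytic on $(0,1)$, such that $y$ is semi-algebraic, $z$ is non-constant and $z(0)$ is one of these points \cite[Corollary 7.2]{HP2}.
\item[(C)] If $z_1,\dots,z_r$ are non-constant holomorphic germs with values in $\HH$, and no two of the $j(z_a)$ satisfy a modular equation, then $\trdeg_\CC\CC(z,j(z))\geq r+1$ \cite{PT}.
\item[(D)] There is $N_V$ with the following property. Let $A\subset V$ be optimal, and let $p_I$ be the projection to the coordinates which are constant on $A$. Then either $A$ lies in a hypersurface $\Phi_N(x_a,x_b)=0$ with $N\leq N_V$, or $A$ is a component of a fibre of $p_I|_V$ and no modular relation holds on $A$ between the other coordinates. This follows from \cite[Propositions 4.5 and 6.6]{HP2}, whose hypothesis is proved in \cite{PT}.
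\end{itemize}

\begin{proof}[Proof of Proposition~\ref{count}]
We first show that only finitely many $\kappa$-tame points $s$ are optimal. Let $K$ be a number field of definition of $V$, and let $d=[K(s):K]$. The levels of $s$ are $\ll d^\kappa$. By Siegel's theorem, the discriminants of its CM coordinates are $\ll d^3$. As $s$ is a component of $V\cap\la s\ra$, it is enough to bound $d$.

Let $I_0$ index the CM coordinates of $s$. Let $I_1,\dots,I_m$ index the isogeny classes of the others, and choose $a_i\in I_i$. Lift each conjugate of $s$ over $K$ to a point $z\in\mathcal F^n$. For $a\in I_0$, the number $z_a$ is quadratic of height $\ll d^3$. For $b\in I_i$ one has $z_b=\gamma_bz_{a_i}$, with an integral matrix $\gamma_b$ whose entries are $\ll d^{10\kappa}$ \cite[Lemma 5.2]{HP1}.

Let $\mathcal X$ be the set of $(y,z)$ where $z\in\mathcal F^n$ lies above $V$, and $y$ consists of the real and imaginary parts of the $z_a$ $(a\in I_0)$ together with matrices $\gamma_b\in\mathrm{GL}_2(\RR)^+$ satisfying these relations. It is definable by (A), and there are finitely many such sets. If $d$ is large, (B) provides a path in $\mathcal X$.

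The Zariski closure $A\subset V$ of the image of the path is irreducible, has positive dimension, and contains a conjugate $s'$ of $s$. Let $m_0$ be the number of classes $I_i$ $(i\geq1)$ containing a coordinate which is constant on $A$. Let $r$ be the number of classes, for modular relations on $A$, of the non-constant coordinates. Then $\dim\la A\ra=r+m_0$.

Along the path, $\CC(y)$ has transcendence degree at most $1$. Each of the $m_0$ classes above has its coordinates $z_b$ in $\CC(y)$, so $\CC(z)$ has transcendence degree at most $1+m-m_0$. By (C),
$$\dim A\geq r-m+m_0.$$
So $\operatorname{def}A\leq m=\operatorname{def}\{s'\}$. This contradicts the optimality of $s'$.

We now argue by induction on $\dim V$. If $V$ is a point, it is not unlikely. Let $s$ be tame and unlikely, and choose an optimal $A\ni s$ with
$$\operatorname{def}A\leq\dim\la s\ra<n-\dim V.$$
By the first step we may assume that $\dim A>0$. After removing a proper closed subset of $V$, we may assume that we are in the second case of (D) and that $\dim A=\dim V-\dim V_I$, where $V_I$ is the closure of $p_I(V)$. Then
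$$\operatorname{def}A=\dim\la p_I(s)\ra+n-|I|-\dim A.$$
Hence $\dim\la p_I(s)\ra+\dim V_I<|I|$. So $p_I(s)$ is a tame unlikely point of $V_I$. As $\dim V_I<\dim V$ and $V_I$ lies in no proper special subvariety, the induction hypothesis applies.
\end{proof}

\subsection{Proof of Theorem~\ref{main}(2)}
Suppose that no non-CM coordinate of $s$ is isogenous to a different conjugate of itself. Let $x=(s_a,s_b)$ be an isogenous non-CM pair. A conjugate $x^\sigma$ related to $x$ has both its coordinates in the isogeny class of $s_a$ and $s_b$, so $x^\sigma=x$. By Theorem~\ref{galois}, $s$ is $\kappa$-tame. We conclude by Proposition~\ref{count}. \qed

\subsection{Proof of Theorem~\ref{main}(1)}
Let $s\in V$ be unlikely, and let $d=[\QQ(s):\QQ]$. On the curve $V$, every non-constant coordinate of $s$ has degree $\gg d$, and its height is comparable to $h(s)$ up to $O(1)$. Since $V$ lies in no proper special subvariety, a constant coordinate is not CM, and two constant coordinates are not isogenous.

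We show that $h(s)\ll d^C$. By \eqref{isog}, this implies that $s$ is $\kappa'$-tame for some $\kappa'$ depending only on $V$, and Proposition~\ref{count} then finishes the proof.

If $s$ has a CM coordinate, of discriminant $\Delta_0$, then $h(s)\ll|\Delta_0|^{1/2}\ll d^{3/2}$.

Otherwise $s$ has two different pairs of isogenous coordinates. One of them, say $x=(s_a,s_b)$, corresponds to a pair $\{a,b\}$ which is not exceptional. Let $N$ be its level. We claim that
\begin{equation}\label{last}
N\ll d^C\qquad\text{or}\qquad h(s)\ll(d\log3N)^C.
\end{equation}

If $x_a$ and $x_b$ have different degrees on $V$, then $h(s)\ll\log3N$ by \eqref{paz} and the height machine, as in \cite{HP1}.

If they have the same degree, then $\cC=V_{ab}$ is not self-related. By Theorem~\ref{galois} we may assume that a conjugate $x^\sigma\neq x$ lies in
$$\cC^\sigma\cap T_{m_1,m_2}(\cC)\qquad\text{or}\qquad\cC^\sigma\cap T_{m_1,m_2}(\cC^t),$$
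with $m_1,m_2\leq(2d\log3N)^\kappa$. In the first case $(m_1,m_2)\neq(1,1)$, because $x^\sigma\neq x$. So the intersection is finite in both cases. The polynomial $\Phi_m$ has degree and logarithmic height $O(m^2)$ \cite{Co}. The B\'ezout bound therefore gives the second inequality of \eqref{last}.

By \eqref{isog}, the second inequality of \eqref{last} implies the first. Finally, $s$ is an isolated point of $V\cap\{\Phi_N(x_a,x_b)=0\}$. Hence $h(s)\ll N^C\ll d^C$. \qed

\appendix

\section{Curves in general position}\label{general}

We prove Corollary~\ref{cor}. The coordinates are non-constant and have no common pole, so $V$ lies in no proper special subvariety. By Theorem~\ref{main}(1), it suffices to show that no projection $\cC=V_{ab}$ is self-related.

Remove from the given curve the points where $x_a$ or $x_b$ lies in $\{0,1728,\infty\}$. Consider the monodromy group of the complement in $\mathrm{PSL}_2(\ZZ)^2$. It surjects onto each factor. Otherwise $x_a$ or $x_b$ would factor through a non-trivial covering of $\PP^1$, which would be unramified everywhere.

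The local monodromy at a pole of $x_a$ is conjugate to $\left(\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)^{\pm1},1\right)$. The conjugates of this element generate the first factor, and the same argument applies to the second. So the monodromy group is all of $\mathrm{PSL}_2(\ZZ)^2$, and every $T_{m_1,m_2}(\cC)$ is irreducible. This also holds for the conjugates of $\cC$ and for their transposes.

Let $\cC'$ be a conjugate of $\cC$ or of $\cC^t$, and suppose that $\cC'\subset T_{m_1,m_2}(\cC)$. By irreducibility $\cC'=T_{m_1,m_2}(\cC)$, and by symmetry $\cC=T_{m_1,m_2}(\cC')$. The values of $x_b$ at the poles of $x_a$ then form a finite non-empty subset of $\CC$, stable under the square of the correspondence $\Phi_{m_2}=0$. The orbits of this correspondence are infinite unless $m_2=1$. In the same way $m_1=1$.

Thus $\cC'=\cC$. The hypothesis excludes this when $\cC'$ is a conjugate of $\cC^t$. So $\cC$ is not self-related. \qed

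\begin{thebibliography}{99}
\bibitem{An1} Y. Andr\'e, {\em $G$-functions and geometry}, Vieweg, 1989.
\bibitem{An2} Y. Andr\'e, Mumford-Tate groups of mixed Hodge structures and the theorem of the fixed part, Compositio Math. 82 (1992).
\bibitem{Bo} E. Bombieri, On $G$-functions, in {\em Recent progress in analytic number theory}, vol.~2, Academic Press, 1981.
\bibitem{Co} P. Cohen, On the coefficients of the transformation polynomials for the elliptic modular function, Math. Proc. Cambridge Philos. Soc. 95 (1984).
\bibitem{DO} C. Daw, M. Orr, Zilber-Pink in a product of modular curves assuming multiplicative degeneration, Duke Math. J. 174 (2025).
\bibitem{GR} \'E. Gaudron, G. R\'emond, Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies, Comment. Math. Helv. 89 (2014).
\bibitem{GJ} R. Godement, H. Jacquet, {\em Zeta functions of simple algebras}, Lecture Notes in Math. 260, 1972.
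\bibitem{HP1} P. Habegger, J. Pila, Some unlikely intersections beyond Andr\'e-Oort, Compositio Math. 148 (2012).
\bibitem{HP2} P. Habegger, J. Pila, O-minimality and certain atypical intersections, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
\bibitem{KM} N. Katz, B. Mazur, {\em Arithmetic moduli of elliptic curves}, Princeton, 1985.
\bibitem{KUY} B. Klingler, E. Ullmo, A. Yafaev, The hyperbolic Ax-Lindemann-Weierstra\ss\ conjecture, Publ. Math. IH\'ES 123 (2016).
\bibitem{KL} V. Kolyvagin, D. Logachev, Finiteness of the Shafarevich-Tate group and the group of rational points for some modular abelian varieties, Leningrad Math. J. 1 (1990).
\bibitem{KPS} T. Krick, L. M. Pardo, M. Sombra, Sharp estimates for the arithmetic Nullstellensatz, Duke Math. J. 109 (2001).
\bibitem{Ma} B. Mazur, Rational isogenies of prime degree, Invent. Math. 44 (1978).
\bibitem{Me} L. Merel, Bornes pour la torsion des courbes elliptiques sur les corps de nombres, Invent. Math. 124 (1996).
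\bibitem{Mo} B. Moonen, Linearity properties of Shimura varieties I, J. Algebraic Geom. 7 (1998).
\bibitem{OA} OpenAI, Elliptic squares and Zilber-Pink for curves in $\mathcal A_2$, preprint (2026), github.com/openai/math.
\bibitem{Pap} G. Papas, The Zilber-Pink conjecture for curves in $Y(1)^3$, arXiv:2611.39180.
\bibitem{Par} P. Parent, Heights on squares of modular curves, with an appendix by P. Autissier, Algebra Number Theory 12 (2018).
\bibitem{Paz} F. Pazuki, Modular invariants and isogenies, Int. J. Number Theory 15 (2019).
\bibitem{PeS} Y. Peterzil, S. Starchenko, Uniform definability of the Weierstrass $\wp$ functions and generalized tori of dimension one, Selecta Math. 10 (2004).
\bibitem{Pi} J. Pila, O-minimality and the Andr\'e-Oort conjecture for $\CC^n$, Ann. of Math. 173 (2011).
\bibitem{PT} J. Pila, J. Tsimerman, Ax-Schanuel for the $j$-function, Duke Math. J. 165 (2016).
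\bibitem{Pink} R. Pink, A common generalization of the conjectures of Andr\'e-Oort, Manin-Mumford, and Mordell-Lang, preprint (2005).
\bibitem{Se} A. Selberg, On the estimation of Fourier coefficients of modular forms, Proc. Sympos. Pure Math. 8 (1965).
\bibitem{Sh} G. Shimura, On the periods of modular forms, Math. Ann. 229 (1977).
\bibitem{Th} A. Thuillier, {\em Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne}, thesis, Rennes, 2005.
\bibitem{Zh} S. Zhang, Admissible pairing on a curve, Invent. Math. 112 (1993).
\bibitem{Zi} B. Zilber, Exponential sums equations and the Schanuel conjecture, J. London Math. Soc. 65 (2002).
\bibitem{SA} {\em On the Zilber-Pink conjecture for complex semiabelian varieties}, arXiv:2612.22379.
\end{thebibliography}

\end{document}
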